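\documentclass[11pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim*}{Claim}

\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathfrak M}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\langle #1\rangle}
\newcommand{\fin}{\mathrel{\#}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Uncountably categorical Banach spaces]{\rm Invariant hilbertian sums:\\ the structure of uncountably categorical\\ Banach spaces}
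\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Banach space is uncountably categorical if and only if its elementary class consists of the infinite dimensional spaces $E\oplus(F\otimes H)$. Here $E$ is a fixed separable space, $F$ is a fixed finite dimensional space, $H$ runs over the real Hilbert spaces, and the norm is invariant under the orthogonal group of $H$. Hence every such space is superreflexive and asymptotically hilbertian, and its class has either one or countably many separable members. We also remove the rigidity hypothesis from the criterion of Henson and Raynaud.
\end{abstract}

\section{Introduction}

Our purpose is to describe the elementary class of an arbitrary uncountably categorical Banach space. The description is geometric; its proof combines stability theory with functional analysis.

We first recall the terms. The \emph{elementary class} of an infinite dimensional Banach space $X$ consists of the spaces having an ultrapower linearly isometric to an ultrapower of $X$. These are the models of the theory of $X$ in continuous logic \cite{BBHU}. The space is \emph{uncountably categorical} if this class has a single member, up to linear isometry, in some uncountable density character. The same then holds in all of them \cite{BY,SU1}.

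Henson conjectured that such a space is always very close to a Hilbert space. Shelah and Usvyatsov \cite{SU2} proved a model-theoretic form of this: every nonseparable model is prime over a separable model together with a Morley sequence isometric to an orthonormal basis. Hanson \cite{Ha1,Ha2} sharpened their analysis by means of indiscernible subspaces. These results do not describe the prime models as Banach spaces. It is also asked in \cite{SU2} whether the base can be the prime model of the theory, and an analogue of the Baldwin--Lachlan theorem is conjectured there.

In the other direction, Henson and Raynaud \cite[Theorem 2.1]{HR} showed that the elementary class of a $\Delta_2$ modular space $G$ consists of the modular sums $G\oplus_m K$, with $K$ a Hilbert space, under two hypotheses:
\begin{itemize}
\item[\it i)] every ultrapower of $G$ is such a sum;
\item[\it ii)] every isometric embedding of $G$ in such a sum has range $G$.
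\end{itemize}
Recently Khanaki and Poitevin \cite{KP} classified the separable models of a particular unstable renorming of $\ell_2$; a Hilbert summand of variable dimension occurs there as well.

We show that a description of this kind holds for \emph{every} uncountably categorical space, once finitely many linked copies of the Hilbert space are allowed. This gives a geometric form of Henson's conjecture and settles the two points from \cite{SU2} just mentioned. We also show that hypothesis (ii) is not needed for categoricity.

The results are stated in Section \ref{sec:pattern}. Section \ref{sec:types} sets up a calculus of normalized sums, based on the convolution of types of Krivine and Maurey \cite{KM}, and Section \ref{sec:super} uses it to prove superreflexivity. In Section \ref{sec:linear} we differentiate definable functions, so that dependence between types becomes linear dependence. The linear dependences form a von Neumann algebra, which is shown in Section \ref{sec:algebra} to have a minimal projection. The main theorem follows in Section \ref{sec:class}, and Section \ref{sec:addendum} returns to modular sums.

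Scalars may be real or complex, and $\K$ denotes the scalar field. In the proofs a complex space is treated as a real space with a symbol for multiplication by $i$. Tensor products are over $\R$.

\section{The general pattern}\label{sec:pattern}

An \emph{invariant sum} is given by a separable Banach space $E$, a finite dimensional space $F\ne0$, and a norm on $E\oplus(F\otimes\ell_2)$. The norm must be equivalent to the product norm and invariant under the orthogonal group of real $\ell_2$. Every tensor has finite rank, so this determines a Banach space
\[Y_H=E\oplus(F\otimes H)\]
for each real Hilbert space $H$, of finite or infinite dimension.

\begin{theorem}\label{main}
For an infinite dimensional Banach space $X$ the following assertions are equivalent:
\begin{itemize}
\item[\it a)] $X$ is uncountably categorical;
\item[\it b)] for some invariant sum, the elementary class of $X$ consists exactly of the infinite dimensional spaces $Y_H$.
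\end{itemize}
The sum can be chosen so that $E$ is the algebraic closure of the empty set, every inclusion $Y_H\subset Y_{H'}$ between members of the class is elementary, and two members $Y_H$, $Y_{H'}$ are linearly isometric only if $\dim H=\dim H'$.
\end{theorem}

That (b) implies (a) is clear. The converse has the following consequences.

\begin{corollary}\label{cor:main}
An uncountably categorical space $X$ is superreflexive, and $X_\U/X$ is isomorphic to a Hilbert space for every ultrafilter $\U$. Its class has one separable member if $\dim E<\infty$, and $\aleph_0$ separable members otherwise.
\end{corollary}

Thus $X$ is asymptotically hilbertian in the isomorphic sense.

\begin{remark}
Theorem \ref{main} does not say that every invariant sum is categorical. The sum $H\oplus_\infty H$ is not, because the two dimensions can vary separately. The next theorem shows that no such obstruction arises when $F=\K$.
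\end{remark}

Let $G$ be a Banach space, and extend its norm to $G\oplus\K$ so that $\|(x,t)\|=\|(x,|t|)\|$. For a Hilbert space $K$ over $\K$, norm $G\oplus K$ by $\|x+k\|=\|(x,\|k\|)\|$. Modular sums are of this form.

\begin{theorem}\label{criterion}
Let $X$ be infinite dimensional, and suppose that every ultrapower of $X$ is linearly isometric to $G\oplus K$ for some Hilbert space $K$. Then $X$ is uncountably categorical. There is a separable closed subspace $E\subset G$ such that the elementary class of $X$ consists exactly of the infinite dimensional spaces $E\oplus K$.
\end{theorem}

\section{Gaussian types and normalized sums}\label{sec:types}

Let $T$ be the theory of an infinite dimensional Banach space, with monster model $\M$. Models are small elementary submodels of $\M$, and $\acl$, $\dcl$ denote sets of vectors. We rely on the following results of \cite{BY,SU1}; see also \cite{SU2}.

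\begin{fact}\label{fact:cat}
If $T$ is uncountably categorical, then the types over a separable model form a separable space for the metric $d$. In particular $T$ is stable. There is an atomic model over every set, and every nonseparable model is $\aleph_1$-saturated.
\end{fact}

From now on $T$ is stable, and we use the forking calculus \cite{BU}, writing $a\perp_Bc$ for independence. A type over a model $M$ is identified with its global nonforking extension, which is said to be \emph{based on} $M$. A global type is based on $M$ exactly when it is $\Aut(\M/M)$-invariant, and the type of a countable tuple is based on some separable model.

Ultrafilters $\U$ are nonprincipal and on $\mathbb N$, and $M_\U$ is viewed as a model containing $M$. A bounded sequence of types $\tp(x_n/M)$ has the \emph{ultralimit} $\tp([x_n]_\U/M_\U)$. By uniform definability of types, independence passes to ultralimits, and a constant sequence $\sigma$ has ultralimit $\sigma$.

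\begin{lemma}\label{domination}
Let $T$ be uncountably categorical, $M$ separable, $q\in S_1(M)$ nonalgebraic, and $y\in\M$. There is a countable Morley sequence $h$ in $q$ such that $\tp(y/Mh)$ is isolated. For such $h$, $c\perp_Mh$ implies $c\perp_Mhy$.
\end{lemma}

\begin{proof}
An atomic model over $M$ and an uncountable Morley sequence realizes $\tp(y/M)$. The distance to an isolated type is definable from countably many parameters, which gives $h$.

For a formula $\varphi(v,w)$ over $Mh$, the oscillation of $\varphi(\cdot,w)$ on the realizations of $\tp(y/Mh)$ is a predicate in $w$ definable over $Mh$. It vanishes on $M$. If $c\perp_Mh$, then $\tp(c/Mh)$ is approximately finitely satisfiable in $M$, so the predicate vanishes at $c$. Thus $\tp(y/Mh)$ has a unique extension to $Mhc$, and $y\perp_{Mh}c$.
\end{proof}

We write $\sigma*\tau$ for the type of the sum of independent realizations, and $\|\sigma\|$ for the norm of a realization. Tuples carry the maximum norm.

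A type over $M$ of a finite or countable tuple is \emph{Gaussian} if independent realizations $x,x'$ satisfy
\[(ax+bx',\,bx-ax')\equiv_M(x,x')\qquad(a^2+b^2=1).\]
We then also call $x$ Gaussian over $M$. For a Morley family $(x_i)$ put $x(\xi)=\sum\xi_ix_i$. The map $\xi\mapsto x(\xi)$ takes orthonormal families to Morley families. Gaussian types are preserved by linear maps, independent juxtaposition, $d$-limits and ultralimits. Nonzero Gaussian $1$-types exist: minimal wide types exist by \cite{SU2}, and their Morley sequences are the orthonormal bases of indiscernible subspaces \cite[Section 3]{Ha1}.

For Gaussian $\sigma$, let $\sigma^t$ be the type of $\sqrt t\,x$, so that $\sigma^s*\sigma^t=\sigma^{s+t}$. Write $\sigma\le\tau$ if $\tau=\sigma*\sigma'$ with $\sigma'$ Gaussian. Replacing $n$ copies of $\sigma$ by copies of $\sigma'$ one at a time, in the presence of $\tau$, gives
\begin{equation}\label{cancel}
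\sqrt n\,d(\sigma,\sigma')\le n\,d(\sigma*\tau,\sigma'*\tau)+2\|\tau\|
\end{equation}
for Gaussian types. In particular convolution is cancellative. So if $\sigma$ and $\sigma*\sigma'$ are based on $M$, then $\sigma'$ is too.

A Gaussian $1$-type $p$ based on $M$ is \emph{rigid over $M$} if for each $\eps>0$ it has a neighbourhood $O$ in the logic topology of $S_1(M)$ with this property: every global Gaussian type whose restriction lies in $O$ is within distance $\eps$ of $p$. Rigidity persists when $M$ is enlarged.

\begin{lemma}\label{rigid}
If $T$ is uncountably categorical, there is a nonzero rigid Gaussian type. If $p$ is rigid over $M$ and $\sigma\le p^t$ is based on $M$, then $\sigma$ is rigid over $M$.
\end{lemma}

\begin{proof}
Every nonempty set of global types has nonempty relatively open subsets of arbitrarily small diameter. Otherwise the lower semicontinuity of $d$ would give a binary tree of neighbourhoods, and hence continuum many $\eps$-separated types over a countable set.

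Choose basic open sets $O_1\subset\{\frac12<\|x\|<2\}$ and $\overline{O_{k+1}}\subset O_k$ such that the Gaussian types in $O_k$ form a nonempty set of diameter at most $1/k$. These sets converge for $d$ to a Gaussian type $p\in\bigcap O_k$. It is rigid over any base containing the parameters used.

For the second assertion, write $p^t=\sigma*\sigma'$. Convolution with $\sigma'$ is continuous on $S_1(M)$, since $\sigma'$ is definable over $M$. Now use the rigidity of $p^t$ and \eqref{cancel}.
\end{proof}

Fix a model $M$ and $s\in\{1,2\}$. For a finite tuple $y$ with Morley sequence $(y_i)$ over $M$, put
\[\nu(y)=\sup_n n^{-1/s}\|y_1+\dots+y_n\|.\]
We consider only tuples for which this norm is finite. If $\sigma=\tp(y/M)$, its \emph{flat limit} $\sigma_\U$ is the ultralimit of the types of $n^{-1/s}(y_1+\dots+y_n)$. Put $\delta(\sigma,\tau)=\sup_\U d(\sigma_\U,\tau_\U)$.

We have $(\sigma*\tau)_\U=\sigma_\U*\tau_\U$ and $\delta(\tp y,\tp y')\le\nu(y-y')$. Reindexing the ultrafilter gives $\delta(\sigma^{*k},\tau^{*k})=k^{1/s}\delta(\sigma,\tau)$. As in \eqref{cancel},
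\[k^{1/s}\delta(\sigma,\tau)\le k\,\delta(\sigma*\pi,\tau*\pi)+2\nu(\pi).\]
So the types of a given length, modulo $\delta=0$, embed in a torsion-free abelian group $\mathcal W$. We write $\fl y$ or $\fl\sigma$ for the class of a type. If $s=1$, the inequality shows that $\delta$ is translation invariant, so it defines a norm $|\cdot|$ on $\mathcal W$ with $|kw|=k|w|$. If $s=2$, then
\begin{equation}\label{arch}
k(\fl\sigma-\fl\tau)=\fl\alpha-\fl\beta\quad\Longrightarrow\quad\sqrt k\,\delta(\sigma,\tau)\le\nu(\alpha)+\nu(\beta).
\end{equation}

Write $u\fin v$ if every flat limit of $(u,v)$ is an independent pair. Equivalently, $\fl{(u,v)}=\fl{(u,0)}+\fl{(0,v)}$. This holds when $u\perp_Mv$.

\begin{lemma}\label{locality}
If $u,v,w$ have the same length and $u\fin v$, then
\[\fl{w+u+v}+\fl w=\fl{w+u}+\fl{w+v}.\]
\end{lemma}

\begin{proof}
Fix $\U$ and $m$. Let $(W,U,V)$ realize the ultralimit of the types of $n^{-1/s}\sum_{i\le n/2^m}(w_i,u_i,v_i)$. Then $U\perp_{M_\U}V$. Take independent copies $U_g,V_g$ indexed by $g\in\mathbb F_2^{m+1}$. For each $a\in\mathbb F_2^{m+1}$, choose $W_{g,a}$ so that the triples $(W_{g,a},U_g,V_{g+a})$, as $g$ varies, are independent copies of $(W,U,V)$. For $b\neq0$ put
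\[y_a=\sum_gW_{g,a},\qquad x_b=\sum_{b\cdot g=0}(U_g+V_g).\]
These tuples are bounded independently of $m$.

If $a\cdot b=0$, half of the triples contribute $W+U+V$ to $y_a+x_b$, and half contribute $W$. If $a\cdot b=1$, half contribute $W+U$ and half $W+V$. So $y_a+x_b$ realizes the flat limit of the left side in the first case, and of the right side in the second. These two types do not depend on $m$. If they differed, taking $a=e_i$ and $b=e_1+\dots+e_j$ would give the order property.
\end{proof}

\section{Superreflexivity}\label{sec:super}

\begin{theorem}\label{super}
If $T$ is uncountably categorical, then $\M$ is superreflexive.
\end{theorem}

We need a configuration of vectors. It is obtained by tensoring and sampling, as in \cite{AS,Fe}.

\begin{lemma}\label{vectors}
There is $\rho_0\in(0,1)$ with the following property. For every $\eps>0$ there are an integer $\alpha$ and unit vectors $\xi,\xi_1,\dots,\xi_m\in\ell_2$ such that $\alpha^2<\eps m$, $(\xi|\xi_i)=\rho_0$ for all $i$, and any $\alpha+1$ of the $\xi_i$ include an orthogonal pair.
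\end{lemma}

\begin{proof}
By Frankl and Rödl \cite[Theorem 1.10]{FR}, there is $\theta<1$ such that, for large $n$ divisible by $3$, a subset of $\{\pm1\}^n$ avoiding Hamming distance $2n/3$ has density at most $\theta^n$. Fix $k$ with $\theta^k<1/4$. For $v=(v^1,\dots,v^k)\in(\{\pm1\}^n)^k$ put
\[\xi_v=\bigotimes_{l\le k}\Bigl(\tfrac12,\tfrac{\sqrt3}{2\sqrt n}\,v^l\Bigr),\qquad \xi=(1,0)^{\otimes k}.\]
Then $(\xi|\xi_v)=2^{-k}=:\rho_0$, and $\xi_v\perp\xi_w$ as soon as some $v^l,w^l$ are at distance $2n/3$. So a family without an orthogonal pair lies in a product set of density at most $\theta^{kn}$. There are at most $2^\alpha$ product sets, where $\alpha=k2^n$.

Choose $m=\lfloor\theta^{-kn}\rfloor$ points independently at random. A given product set of that density contains $\alpha$ of them with probability at most $1/\alpha!$. For large $n$ we have $2^\alpha<\alpha!$ and $\alpha^2<\eps m$.
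\end{proof}

\begin{proof}[Proof of Theorem \ref{super}]
It suffices to prove that $\M$ is reflexive. If it is not, James's criterion and Ramsey's theorem give an indiscernible sequence violating
\begin{equation}\label{cesaro}
\tfrac1n\Bigl\|\sum_{i\le n}(y_i-y_{n+i})\Bigr\|\longrightarrow0.
\end{equation}
A Morley sequence in its limit type violates \eqref{cesaro} too. So let $M$ be a separable model on which a nonzero Gaussian type $q$ is based, and let $y_0\in\M$. We prove \eqref{cesaro} for Morley sequences in $\tp(y_0/M)$, working with $s=1$.

Choose $h$ for $y_0$ and $q$ by Lemma \ref{domination}. It is a Gaussian tuple, so we can form a family $h(\xi)$, $\xi\in\ell_2$, from independent copies of it. For a unit vector $\xi$ put
\[D_\xi=\{y:(y,h(\xi))\equiv_M(y_0,h)\}.\]
Let $R$ be the set of $\rho\in[0,1)$ such that $y\fin y'$ whenever $y\in D_\xi$, $y'\in D_{\xi'}$ and $(\xi|\xi')=\rho$. Two applications of Lemma \ref{domination} give $0\in R$.

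\begin{claim*}
Suppose that for every $\eps>0$ there are $\alpha$ and unit vectors $\xi,\xi_1,\dots,\xi_m$ with $\alpha^2<\eps m$ and $(\xi|\xi_i)=\rho\in[0,1)$, such that any $\alpha+1$ of the $\xi_i$ include two whose inner product lies in $R$. Then $\rho\in R$.
\end{claim*}

Let $y\in D_\xi$ and $y'\in D_{\xi'}$ with $(\xi|\xi')=\rho$, and put $\Delta=\fl{(y,y')}-\fl{(y,0)}-\fl{(0,y')}$. By Lemma \ref{domination}, all $h(\xi_i)$ have the same type as $h(\xi')$ over $Myh(\xi)$. So there are $y_i\in D_{\xi_i}$ with $(y,y_i)\equiv_M(y,y')$. For $I\subset\{1,\dots,m\}$ put
\[\Gamma(I)=\Bigl\langle\Bigl(y,\sum_{i\in I}y_i\Bigr)\Bigr\rangle-\Bigl\langle\Bigl(0,\sum_{i\in I}y_i\Bigr)\Bigr\rangle=\sum_{S\subset I}\Gamma_S,\]
where the $\Gamma_S$ are defined by Möbius inversion. Then $|\Gamma(I)|\le\|y\|$ and $\Gamma_{\{i\}}=\Delta$. By Lemma \ref{locality}, $\Gamma_S=0$ if $y_i\fin y_j$ for two distinct $i,j\in S$, and hence whenever $|S|>\alpha$.

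We now use the polynomial method, as in \cite{NS}. By Hahn--Banach there is an additive $\ell:\mathcal W\to\R$ with $|\ell|\le|\cdot|$ and $\ell(\Delta)=|\Delta|$. Let $I$ contain each index independently with probability $t$. The expectation of $\ell(\Gamma(I))$ is a polynomial in $t$ of degree at most $\alpha$, bounded by $\|y\|$ on $[0,1]$. Its derivative at $0$ is $m|\Delta|$. Markov's inequality gives $m|\Delta|\le2\alpha^2\|y\|$. Hence $\Delta=0$, which proves the claim.

By Lemma \ref{vectors}, $\rho_0\in R$. Also $\rho^2\in R$ implies $\rho\in R$: take $\alpha=1$ and $\xi_i=\rho\xi+\sqrt{1-\rho^2}\,\eta_i$, with $\xi,\eta_1,\eta_2,\dots$ orthonormal. So $R$ contains numbers arbitrarily close to $1$.

The distance to $D_\xi$ is a definable predicate of $h(\xi)$, so it depends uniformly continuously on $\xi$. For each $\eps>0$ there are therefore $y,y'\equiv_My_0$ with $y\fin y'$ and $\|y-y'\|<\eps$. Any flat limit of $(y,y')$ is an independent pair at distance at most $\eps$. Thus the upper limit in \eqref{cesaro} is at most $\eps$.
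\end{proof}

\section{Linear functions of Gaussian vectors}\label{sec:linear}

In Sections \ref{sec:linear}--\ref{sec:class} we assume that $T$ is stable and $\M$ is superreflexive. Thus $\M$ has nontrivial type and finite cotype. The letters $C,c$ denote positive constants depending only on $T$.

An indiscernible sequence $(y_j)$ is exchangeable, so the differences $y_j-y_{m+j}$, $j\le m$, are invariant under changes of sign. By the type inequality and convexity, its averages converge to a vector $\bar y$, with
\begin{equation}\label{rate}
\Bigl\|\frac1m\sum_{j\le m}y_j-\bar y\Bigr\|\le Cm^{-c}\|y_1\|.
\end{equation}
Let $\E_By$ be this limit for a Morley sequence in the strong type of $y$ over $B$. It does not depend on the sequence, because two such sequences have a common continuation. The map $\E_B$ is a linear contractive projection onto $\acl(B)$, and $\E_By$ lies in the closed convex hull of the conjugates of $y$ over $\acl(B)$. It follows from the definition that
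\begin{equation}\label{markov}
\E_B\E_{BB'}=\E_B,\qquad\text{and}\qquad y\perp_BB'\ \Longrightarrow\ \E_{BB'}y=\E_By.
\end{equation}

\begin{lemma}\label{acl}
If $h$ is Gaussian over a model $N$, then $\acl(Nh)=\dcl(Nh)$.
\end{lemma}

\begin{proof}
The group $\Aut(\M/Nh)$ acts on $\acl(Nh)$ with compact orbits. By the Peter--Weyl theorem, it suffices to show that it acts trivially on each finite dimensional invariant subspace $Z$.

Let $h'$ be an independent copy of $h$, and let $Z_t$ be the conjugate of $Z$ attached to $h\cos t+h'\sin t$. The unit sphere of $Z$ is compact and invariant, hence definable over $Nh$. So $Z_t$ depends continuously on $t$.

Let $\Gamma$ be the group fixing $h$ and $\acl(Nh')$ pointwise. Averaging over the compact group which it induces on $\acl(Nhh')$ gives a projection $Q$ preserving each $Z_t$. The dimensions of $QZ_t$ and $(1-Q)Z_t$ are lower semicontinuous with constant sum, so they are constant. The second is zero at $t=\pi/2$, so $\Gamma$ fixes $Z$. Finally, by stationarity over $N$, each element of $\Aut(\M/Nh)$ agrees on $\acl(Nh)$ with an element of $\Gamma$.
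\end{proof}

For $f\in\dcl(Nh)$ and $h'\equiv_Nh$, write $f(h')$ for the corresponding conjugate of $f=f(h)$. It depends uniformly continuously on $h'$. Call $f$ \emph{linear} if $f(ah+bh')=af(h)+bf(h')$ for an independent copy $h'$ and $a^2+b^2=1$. Then $(h,f)$ is Gaussian and $\E_Nf=0$. The linear functions form a closed subspace $L_N(h)$.

For $y\in\M$, $f=\E_{Nh}y$ and $|\rho|\le1$, put
\[P_\rho y=\E_{Nh}f\bigl(\rho h+\sqrt{1-\rho^2}\,h'\bigr).\]
This is an abstract Ornstein--Uhlenbeck semigroup. It is contractive and continuous in $\rho$, and by \eqref{markov} it satisfies $P_\rho P_{\rho'}=P_{\rho\rho'}$, $P_0=\E_N$ and $P_1=\E_{Nh}$. When necessary we indicate the data by a superscript $h/N$.

Two further consequences of \eqref{markov} will be used without comment. First, $P_\rho y$ is unchanged if $N$ is enlarged, or Gaussian coordinates are added to $h$, independently of $(h,y)$. Second, if they are enlarged to $N'$ and $(h,g)$ independently of $h$ alone, then $\E_{Nh}P_\rho^{(h,g)/N'}=P_\rho^{h/N}$.

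Part (c) below is a version of the Clark--Ocone formula.

\begin{proposition}\label{Pi}
\begin{itemize}
\item[\it a)] There is a projection $\Pi=\Pi^{h/N}$ of $\M$ onto $L_N(h)$ such that $\|\Pi\|\le C$ and $\|P_\rho-\E_N-\rho\Pi\|\le C\rho^2$.
\item[\it b)] If $h,g$ are independent and Gaussian, then $\Pi^{(h,g)}=\Pi^h+\Pi^g$.
\item[\it c)] Let $0\le\rho<1$ and $h=\sqrt\rho\,h_1+\sqrt{1-\rho}\,h_2$, with $h_1,h_2$ independent copies of $h$. Let $N_1\supset Nh_1$ be a model independent from $h_2$. For $f\in\dcl(Nh)$, the right derivative of $P_\rho f$ is $(1-\rho)^{-1}\E_{Nh}\Pi^{h_2/N_1}f$.
\end{itemize}
\end{proposition}

\begin{proof}
a) We use Pisier's theorem \cite{P}: since $\M$ has nontrivial type, the projection of $L_2(\{\pm1\}^n;\M)$ onto the Walsh functions of degree $k$ has norm at most $C^k$, for all $n$ and $k$.

Let $f\in\dcl(Nh)$. Write $h=n^{-1/2}\sum h_j$ with independent copies $h_j$, and put $\phi(\epsilon)=f(n^{-1/2}\sum\epsilon_jh_j)$. Changes of sign are induced by automorphisms. So the degree $k$ part $\phi_k$ of $\phi$ has constant norm, and this norm is at most $C^k\|f\|$. Let the $\epsilon_j$ be independent random signs of mean $\rho$. The expectation of $\E_{Nh}\phi(\epsilon)=P_{n^{-1}\sum\epsilon_j}f$ is
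\[\sum_k\rho^k\,\E_{Nh}\phi_k(1,\dots,1),\]
and it tends to $P_\rho f$ as $n\to\infty$. The terms with $k\ge2$ contribute $O(\rho^2)\|f\|$ for small $\rho$, uniformly in $n$. Hence the coefficients of $\rho$ form a Cauchy sequence. Their limit $\Pi f$ satisfies the stated estimates, and we put $\Pi y=\Pi\E_{Nh}y$.

The semigroup law gives $P_\rho\Pi=\rho\Pi$ for $\rho\ge0$, and $\Pi$ clearly fixes $L_N(h)$. It remains to show that $f$ is linear if $P_\rho f=\rho f$ for $\rho\geq0$. For $a,b\ge0$ with $a^2+b^2=1$, put $g=f(ah+bh')-af(h)-bf(h')$. Then $\E_{Nh}g=\E_{Nh'}g=0$ and $P_\rho^{(h,h')}g=\rho g$. But $P_\rho^{(h,h')}$ is the product of the semigroups in the two variables, each taken over an independent model containing the other variable. Applying our estimate in each variable gives $\|P_\rho^{(h,h')}g\|\le C\rho^2\|g\|$. So $g=0$.

Write $h=(h_++h_-)/\sqrt2$ with $h_\pm=(h\pm h')/\sqrt2$, and expand $f(h)$ twice. This gives $f(h')+f(-h')=0$. So $f$ is odd, and linearity holds for all signs of $a,b$.

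b) Let $f$ be linear in $(h,g)$, and let $(h',g')$ be an independent copy. Then $f(h,g)+f(h',g')=f(h,g')+f(h',g)$. Applying $\E_{Nhg}$ gives $f=\E_{Nh}f+\E_{Ng}f$. Take $f=\Pi^{(h,g)}y$.

c) We have $\E_{Nh}P_t^{h_2/N_1}f=P_{\rho+(1-\rho)t}f$. Differentiate at $t=0$.
\end{proof}

From now on $s=2$. Fix a model $M$, and let $V$ be the $\nu$-closure of the span of the vectors which are Gaussian over $M$. A Gaussian type is its own flat limit.

\begin{lemma}\label{quadratic}
On $V^k$ the map $\fl{u+v}-\fl u-\fl v$ is biadditive, and every flat limit is Gaussian. For $u\in V$, the set $\{v\in V:u\fin v\}$ is a $\nu$-closed subspace. Two tuples satisfy $\fin$ if each pair of their coordinates does.
\end{lemma}

\begin{proof}
Let $u$ be a Gaussian tuple, $w\in V^k$, and $u'$ a copy of $u$ independent from $(u,w)$. Apply Lemma \ref{locality} to the independent pair $u+u'$, $u-u'$ and to $w-u$. This gives
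\[\fl{w+u}+\fl{w-u}=\fl{w+u'}+\fl{w-u'}=2\fl w+2\fl u.\]
So for Gaussian tuples $u_1,\dots,u_m$ and integers $t_i$,
\[\Bigl\langle\sum t_iu_i\Bigr\rangle=\sum t_i^2\fl{u_i}+\sum_{|S|\ge2}D_S\prod_{i\in S}t_i\]
with $D_S\in\mathcal W$. The element $t^{|S|}D_S$ is an alternating sum of the classes $\fl{t\sum_{i\in S'}u_i}$, $S'\subset S$, and these tuples have $\nu$-norm $O(t)$. By \eqref{arch}, $D_S=0$ when $|S|\ge3$.

Thus $\fl\cdot$ is quadratic on the span of the Gaussian tuples, and by continuity on $V^k$. The assertions about $\fin$ follow. If $y'$ is an independent copy of $y\in V^k$, and $a,b$ are rational with $a^2+b^2=1$, then
\[\fl{(ay+by',by-ay')}=\fl{(ay,by)}+\fl{(by,-ay)}=\fl{(y,0)}+\fl{(0,y)}.\]
Hence the flat limits of $y$ are Gaussian.
\end{proof}

\begin{lemma}\label{orth}
Let $y\in V$.
\begin{itemize}
\item[\it a)] If $B\supset M$, then $\E_By\in V$, and $u\fin y-\E_By$ for all $u\in V\cap\acl(B)$.
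\item[\it b)] If $h$ is Gaussian over $N\succeq M$, then $\Pi y\in V$, and $u\fin y-\Pi y$ for all $u\in V\cap L_N(h)$.
\end{itemize}
\end{lemma}

\begin{proof}
The estimates \eqref{rate} and \ref{Pi}(a) also hold for the norm $\nu$. To see this, take $n$ copies of all the data, independent over $M$. For \eqref{rate}, note that the termwise sum of the $n$ sequences is again exchangeable. For \ref{Pi}(a), use the juxtaposition of the $n$ copies of $h$, over an independent model containing the $n$ copies of $N$.

a) If $y'$ is conjugate to $y$ over $\acl(B)$, then $u\fin y-y'$ by biadditivity. Average along a Morley sequence.

b) By (a), $P_\rho y\in V$, so $\Pi y\in V$. Write $h=m^{-1/2}\sum h_j$, with the copies $h_j$ independent from $y$ over $Nh$. Put
\[y_m=\sum_j(\E_{Nh_j}-\E_N)y=\sum_j(P_{1/\sqrt m}\,y-\E_Ny)(h_j).\]
Then $y_m-\Pi y$ is the sum of $m$ terms of a Morley sequence over $N$, with mean zero and $\nu$-norm $O(1/m)$. By \eqref{rate}, $\nu(y_m-\Pi y)\to0$.

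Now $\E_{Nh_j}(y-y_m)=\E_Ny$. By (a), $u(h_j)\fin y-y_m-\E_Ny$. Since $\E_Nu(h_j)=0$, part (a) also gives $u(h_j)\fin\E_Ny$. Sum over $j$ and let $m\to\infty$.
\end{proof}

\begin{corollary}\label{regress}
Let $x$ be a finite Gaussian tuple over $M$, and $y$ a vector.
\begin{itemize}
\item[\it a)] If $(x,y)$ is Gaussian, then $f=\E_{Mx}y$ is linear and $y-f\perp_Mx$.
\item[\it b)] If $y\in V$ and $(X,Y)$ realizes a flat limit of $(x,y)$, then $\E_{M_\U X}Y=(\Pi^xy)(X)$. If the type of $Y$ is based on $M$, so is that of $(X,Y)$.
\item[\it c)] If $y$ is Gaussian, there is $y'\equiv_My$ such that $(x,y')$ is Gaussian and $\E_{Mx}g(y')=\Pi^xg(y)$ for all $g\in L_M(y)$.
\end{itemize}
\end{corollary}

\begin{proof}
a) For an independent copy $(x',y')$, the pair $(ax+bx',ay+by')$ is independent from $bx-ax'$. So \eqref{markov} gives $f(ax+bx')=af(x)+bf(x')$. The pair $(x,y-f)$ is its own flat limit, so it is independent by Lemma \ref{orth}(a).

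b) Put $f=\Pi^xy$. By Lemma \ref{orth}(b), $Y=f(X)+Z$, with $Z$ Gaussian and independent from $X$. By cancellation, the type of $Z$ is based on $M$ if that of $Y$ is.

c) Let $(x,y')$ realize a flat limit of $(x,y)$; it is based on $M$ by (b). The corresponding flat limit of $(x,y,g(y))$ is the type of $(x,y',g(y'))$. Apply (b) to $g(y)$.
\end{proof}

We now bring in categoricity.

\begin{lemma}\label{detect}
Let $T$ be uncountably categorical, and let $q\ne0$ be a Gaussian $1$-type based on $M$. Let $W\supset M$ be a closed $\Aut(\M/M)$-invariant subspace, and $y\notin W$. There are $N\succeq M$ and $h\models q|N$ such that $\Pi^{h/N}y\notin W$.
\end{lemma}

\begin{proof}
The space $W$ is stable under every $\E_B$ with $B\supset M$. The condition $\E_Ny\in W$ holds for $N=M$, and passes to closures of unions of chains. By local character there is $N_0\succeq M$ satisfying it, such that $y\perp_{N_0}N'$ for every $N'\succeq N_0$ satisfying it.

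Since $y\notin N_0$, Lemma \ref{domination}, applied over a separable base, gives a finite Morley sequence $h$ in $q|N_0$ with $y\not\perp_{N_0}h$. Extend $N_0h$ to a model $N'$ independent from $y$ over $N_0h$. By the choice of $N_0$, the vector $f=\E_{N_0h}y=\E_{N'}y$ is not in $W$, whereas $\E_{N_0}f\in W$.

A continuous function whose right derivative vanishes is constant. Applying this to $P_\rho f$ modulo $W$, we get from Proposition \ref{Pi}(c) some $h_2,N_1$ with $\Pi^{h_2/N_1}f\notin W$. Choose them independent from $y$ over $N_0h$. Then $\Pi^{h_2/N_1}y=\Pi^{h_2/N_1}f$. By Proposition \ref{Pi}(b), one coordinate of $h_2$ is as required.
\end{proof}

\begin{proposition}\label{couple}
Let $T$ be uncountably categorical, and let $p,q$ be nonzero Gaussian $1$-types with $p$ rigid. Then there is a Gaussian $2$-type with marginals $p,q$ which is not that of an independent pair. It can be based on any $\aleph_1$-saturated model on which $p,q$ are based.
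\end{proposition}

\begin{proof}
Let $q$ be based on $M$ and $p$ rigid over $M$. Let $e\models p$, and put
\[W=\{y:\Pi^{e'/M}y=0\text{ for all }e'\models p|M\}.\]
Since $e\notin W$, Lemma \ref{detect} gives $N$ and $h\models q|N$ such that $y=\Pi^{h/N}e\notin W$. By Lemma \ref{orth}(b), $y\in V$ and $y\fin e-y$.

Fix $\U$, and let $\gamma$ be the flat limit of $y$ over $M$. Then $\gamma\le p$, and $\gamma\ne0$ by Corollary \ref{regress}(b). The flat limit of $e-2y$ is $p$, so by the same corollary the flat limit of $(e,e-2y)$ is based on $M$. Hence $\gamma$ is based on $M$. By Lemma \ref{rigid} it is rigid over $M$.

Take $n$ copies $(N_i,h_i,y_i)$ independent over $M$. Take a model $N^*\supset\bigcup N_i$ independent from them over $\bigcup N_i$. The vector $Y_n=n^{-1/2}\sum y_i$ is Gaussian over $N^*$, and $\tp(Y_n/M)\to\gamma$ along $\U$. By rigidity, for suitable $n$ it is as close as we wish to some $Y\models\gamma|N^*$.

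Write $e^*=Y+Y'\models p|N^*$, with $Y'$ Gaussian and independent from $Y$. Then $\Pi^{e^*/N^*}Y=\E_{N^*e^*}Y$. This vector is nonzero: otherwise $Y\perp_{N^*}e^*$ by Corollary \ref{regress}(a), and $Y=\E_{N^*Y}e^*=0$. Its norm does not depend on $n$. So for suitable $n$ we have $\Pi^{e^*/N^*}Y_n\neq0$, and hence $\Pi^{e^*/N^*}y_i\ne0$ for some $i$.

Since $y_i$ is linear in $h_i$, Corollary \ref{regress}(c) over $N^*$ gives the required type. For the last assertion, move a separable base of this type into the saturated model by an automorphism fixing $p$ and $q$.
\end{proof}

\section{The algebra of couplings}\label{sec:algebra}

In this section $T$ is uncountably categorical. Fix a Gaussian type $p\neq0$ which is rigid over an $\aleph_1$-saturated model $M$. Let $x\models p$ and $L=L_M(x)$.

A \emph{coupling} is a Gaussian type $a=\tp(x,x'/M)$ with $x'\models p$. It acts on $L$ from the right, as a contraction, by $fa=\E_{Mx}f(x')$. By Corollary \ref{regress}(a), $x'=xa+w$ with $w$ Gaussian and independent from $x$. By cancellation, $a\mapsto xa$ is thus a bijection from the couplings onto $\{f\in L:\tp(f)\le p\}$.

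So we may regard the couplings as a set $A_1$ of operators on $L$. Let $A$ be its linear span. We write $a^*=\tp(x',x/M)$ and $S(a)=\tp(x+x'/M)$.

\begin{lemma}\label{Wstar}
$A$ is a real von Neumann algebra with unit ball $A_1$. On bounded sets, $a\mapsto xa$ is a homeomorphism from the weak$^*$ topology to the weak topology of $L$. The type of $xa$ depends only on $aa^*$.
\end{lemma}

\begin{proof}
The set $A_1$ is symmetric and contains $1$, and the independent coupling acts as $0$. It is convex, because the convolution $a^t*b^{1-t}$ of the $2$-types acts as $ta+(1-t)b$. Thus $a\mapsto a^*$ extends linearly to $A$, and
\[S(ta+(1-t)b)=S(a)^t*S(b)^{1-t}.\]
Let $(x,x')\models b$ and $x''=x'a+w$, where $(x',x'')\models a$ and $w$ is independent from $(x,x')$. Then $(x,x'')$ is a coupling acting as $ab$. So $A$ is a $*$-algebra, normed by the gauge of $A_1$.

The set $xA_1$ is norm closed. Indeed, if $f_n\to f$ and $p=\tp(f_n)*\tau_n$, then $(\tau_n)$ is Cauchy by \eqref{cancel}. Being bounded and convex, $xA_1$ is weakly compact. By the Dixmier--Ng theorem \cite{Ng}, $A$ is a dual Banach space with unit ball $A_1$, and its weak$^*$ topology is as stated.

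The coupling $aa^*$ is realized by $(xa+w_1,xa+w_2)$, with $w_1,w_2$ independent copies of $w$. Hence
\begin{equation}\label{S}
S(aa^*)=p^2*\tp(xa)^2\qquad(a\in A_1).
\end{equation}
By cancellation and scaling, $aa^*$ determines $\tp(xa)$.

Let $a,b\in A_1$, $k=\frac12(aa^*+bb^*)$ and $t=\|k\|$. Write $k=tk'+(1-t)0$ with $k'\in A_1$. By Lemma \ref{quadratic}, $S(k')*S(-k')=p^4$. Therefore
\[p^2*\tp(xa)*\tp(xb)=S(k)\le p^{4t}*p^{2(1-t)},\]
and $\tp(xa)\le p^{2t}$. This says that $\|a\|^2\le\|aa^*+bb^*\|$. A real Banach $*$-algebra satisfying this inequality is a real $C^*$-algebra \cite{Pa}. A real $C^*$-algebra with a predual is a real von Neumann algebra, and the predual is unique \cite{IR}.
\end{proof}

Let $z\in A$ be a projection, and put $p_z=\tp(xz)$ and $r=2z-1$. Since $rr^*=1$, we have $xr\models p$, so $fr=f(xr)$ for $f\in L$. The substitution $x\mapsto xr$ fixes $xz$ and changes the sign of $x(1-z)$. By Lemma \ref{acl} and Corollary \ref{regress}(a), these two vectors are independent. Thus $p=p_z*p_{1-z}$.

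Now let $(u,v)$ be Gaussian over $M$, with marginals $p_z$ and $p_{z'}$. Add independent realizations $u'$ of $p_{1-z}$ and $v'$ of $p_{1-z'}$, to get a coupling $a=\tp(u+u',v+v')$. Changing the sign of $u'$ or of $v'$ does not change $a$. Therefore, with $x=u+u'$,
\begin{equation}\label{corner}
a=z'az,\qquad xa=\E_{Mu}v.
\end{equation}

The next proof adapts the familiar use of matrix algebras to produce the order property \cite{FHS}.

\begin{proposition}\label{minimal}
$A$ has a minimal projection.
\end{proposition}

\begin{proof}
1) \emph{There is no nontrivial central projection $z$.} Otherwise, by \eqref{corner}, every Gaussian pair over $M$ with marginals $p_z,p_{1-z}$ would be independent. This contradicts Lemma \ref{rigid} and Proposition \ref{couple}.

2) \emph{Matrix algebras.} Suppose that $A$ has no minimal projection. By (1) and polar decomposition, it has a nonzero corner $zAz\cong M_2(B)$, where $B$ is a $\sigma$-finite corner. The complexification $B_{\mathbb C}$ is a sum of at most two factors. Neither is of type I: if $e$ were a minimal projection of $B_{\mathbb C}$, then $e\vee\bar e$ would give a finite dimensional corner of $B$.

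A $\sigma$-finite von Neumann algebra without type I summand has a faithful normal state whose centralizer is of type II$_1$ (\cite[Theorem 11.1]{HS}; see also the proof of \cite[Lemma 2.1]{HU}). Let $\psi$ be such a state on $B_{\mathbb C}$. Identify $B_{\mathbb C}$ with the commutant of $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in $zAz$, and put
\[\varphi(b)=\tfrac12\operatorname{Re}\psi(zbz+JbJ^*)\qquad(b\in A).\]
Then $\varphi$ is normal and $\varphi(z)=1$. For each $m$, $A$ contains a copy of $M_{2^m}(\R)$ with unit $z$, whose elements $k$ satisfy $\varphi(kb)=\varphi(bk)$ for all $b\in A$.

3) \emph{The order property.} For nonzero $a,b\in\mathbb F_2^m$, let $X_a$ and $Z_b$ be the elements of this copy which act on $\R^{\mathbb F_2^m}$ as translation by $a$ and multiplication by $(-1)^{b\cdot g}$. Put $w=X_a+Z_b$. If $a\cdot b=1$, then $ww^*=2z$, so $\tp(xw)=p_z^2$.

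If $a\cdot b=0$, then $Q=\frac12(z-X_aZ_b)$ is a projection with $Qw=0$ and $\varphi(Q)=\frac12$. Suppose that $d(\tp(xw),p_z^2)<\eps$. Then $\|x'w-\sqrt2\,xz\|<\eps$ for some $x'\models p$. By Corollary \ref{regress}(c), $\Pi^x(x'w)=xwk$ for some $k\in A_1$. So $l=(wk-\sqrt2\,z)Q$ satisfies
\[\|xl\|\le C\eps,\qquad\|l\|\le4,\qquad\varphi(l)=\varphi(Qwk)-\sqrt2\,\varphi(Q)=-1/\sqrt2.\]
The vectors $xl$, for $l$ satisfying the last two conditions, form a weakly compact set which does not contain $0$. Hence $\eps\ge\eps_0$, for some $\eps_0>0$ independent of $m,a,b$.

The type $p_z^2$ is rigid over $M$. So there is a single formula $\chi$ over $M$ such that $\chi(xX_a+xZ_b)$ is $0$ when $a\cdot b=1$, and is at least $1$ when $a\cdot b=0$. As in Lemma \ref{locality}, this contradicts stability.
\end{proof}

Let $z$ be a minimal projection. The self-adjoint elements of $zAz$ are the real multiples of $z$. So $zAz$ is a division algebra, and its dimension is at most $4$ by the Gelfand--Mazur theorem.

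Suppose that $p_z=\sigma*\tau$, with $\sigma,\tau$ Gaussian. By saturation we may assume that they are based on $M$. Apply \eqref{corner} to the pair $(w+w_1,w+w_2)$, where $w\models\sigma$ and $w_1,w_2\models\tau$ are independent. The resulting coupling is self-adjoint, so it equals $tz$, and $S(tz)=p^2*\sigma^2$. If $t\ge0$, then \eqref{S} gives $\sigma=p_z^t$. The case $t<0$ is excluded by \eqref{S} and $S(tz)*S(-tz)=p^4$.

We now \emph{replace $p$ by $p_z$}. It is still rigid over $M$, and it has two further properties.
\begin{itemize}
\item[(P1)] There is $D\subset L_M(x)$ with $\dim D\le4$, such that $\Pi^xx'\in D$ for all $x'\models p|M$.
\item[(P2)] If $(y,e)$ is Gaussian and not independent over a model $N\succeq M$, and $e\models p|N$, then $\E_{Ny}e$ is a nonzero multiple of a realization of $p|N$.
\end{itemize}
Property (P1) follows from \eqref{corner} and Corollary \ref{regress}(c). For (P2), Corollary \ref{regress}(a) shows that $\E_{Ny}e$ is nonzero and that its type is $\le p$.

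\begin{proposition}\label{finite}
The space $F=L_M(x)$ is finite dimensional, and $L_N(x)=F$ whenever $N\succeq M$ and $x\models p|N$.
\end{proposition}

\begin{proof}
The second assertion follows from the first, since by saturation the parameters of a linear function can be moved into $M$ over a separable base for $p$ and $F$.

Suppose that $\dim F=\infty$. For each $n$, Dvoretzky's theorem gives $f_1,\dots,f_n\in F$ with $\frac12|\xi|\le\|\sum\xi_if_i\|\le|\xi|$ for $\xi\in\R^n$. Let $h=(h_1,\dots,h_n)$ be a Morley sequence in $p$, and put
\[y_n=\lambda_n^{-1}\sum_if_i(h_i),\qquad\lambda_n=\Bigl\|\sum_if_i(h_i)\Bigr\|.\]
By finite cotype, $\lambda_n\to\infty$. The vector $y=[y_n]_\U$ is Gaussian over the $\aleph_1$-saturated model $M_\U$. By Proposition \ref{couple} and (P2), some $g\in L_{M_\U}(y)$ realizes $p$.

Write $g=[g_n]_\U$. Any sequence of automorphisms fixing $My_n$ induces an automorphism of $\M_\U$ fixing $g$. We may therefore replace $g_n$ by $\E_{My_n}g_n$, and assume that $g_n\in\dcl(My_n)$. All limits below are along $\U$.

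Since $g$ is odd, $\E_Mg_n\to0$. Since $g$ is linear, $\|P_\rho^{y_n}g_n-\rho g_n\|\to0$ for each $\rho$. By Proposition \ref{Pi}(a), $\|\Pi^{y_n}g_n-g_n\|\to0$. The vectors $\Pi^{y_n}g_n$ are Gaussian over $M$, and their types tend to $p$. By rigidity there are $e_n\models p|M$ with $\|e_n-g_n\|\to0$. As $\Pi^{y_n}g_n$ is linear in $h$, it follows that $g=[\Pi^he_n]_\U$.

By (P1) and Proposition \ref{Pi}(b), $\Pi^he_n=\sum_{k\le4}d_k(h(\xi^k))$ for some $d_k\in D$ and unit vectors $\xi^k\in\R^n$. Let $O$ be the orthogonal map equal to $-1$ on the span of the $\xi^k$ and to $1$ on its complement. An automorphism over $M$ taking each $h(\xi)$ to $h(O\xi)$ changes the sign of $\Pi^he_n$. It moves $y_n$ by
\[-2\lambda_n^{-1}\sum_k\Bigl(\sum_i\eta^k_if_i\Bigr)(h(\eta^k)),\]
where $(\eta^k)$ is an orthonormal basis of that span. This has norm at most $8/\lambda_n$. In the ultrapower we obtain an automorphism fixing $M_\U y$ and taking $g$ to $-g$, which is impossible.
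\end{proof}

\section{The elementary class}\label{sec:class}

Let $p$ be a nonzero Gaussian $1$-type, and $F$ a finite dimensional space of linear functions of $p$. If $H$ is the Hilbert space spanned by a Morley family $h$ in $p$, we map $F\otimes H$ into $\M$ by $f\otimes\xi\mapsto f(h(\xi))$ for unit vectors $\xi$.

This map is injective on $F\otimes\R^k$, as one sees by taking the expectation given each $h_i$. Its norm is orthogonally invariant, and each tensor has rank at most $\dim F$. So the map is an isomorphic embedding, and we identify $F\otimes H$ with its closed image.

Call a model $N$ \emph{linear} for $(p,F)$ if $F$ is the space of all linear functions of $p$ over $N$, and:
\begin{itemize}
\item[(L1)] every finite tuple lies in $N+F\otimes H$, for some Morley family over $N$;
\item[(L2)] for every nonzero $w$ in such an $F\otimes H$, there is $e\in\acl(Nw)$ realizing $p|N$ such that $(w,e)$ is Gaussian over $N$.
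\end{itemize}

\begin{lemma}\label{islinear}
If $T$ is uncountably categorical and $M,p,F$ are as in Proposition \ref{finite}, then every $N\succeq M$ is linear.
\end{lemma}

\begin{proof}
A nonzero $w\in F\otimes H$ depends on some realization of $p$ in $H$, so (L2) follows from (P2).

For (L1), let $y$ be a finite tuple. Choose a maximal Morley family $h=(h_i)$ in $p|N$ such that $\Pi^{h_i/N}y\ne0$ for every $i$. It is countable by local character. Let $N'\supset Nh$ be a model independent from $y$ over $Nh$.

Suppose that a coordinate $v$ of $y$ is not in $N'$. Lemma \ref{detect}, with $W=N'$, gives $N''\succeq N'$ and $e\models p|N''$ such that $\Pi^{e/N''}v=f(e)\ne0$. Here $f\in F$ by Proposition \ref{finite}. Then $\Pi^{e/N}v=\E_{Ne}f(e)=f(e)\neq0$, contrary to maximality. So $y$ lies in $N'$, and hence in $\acl(Nh)=\dcl(Nh)$.

It remains to show that $\dcl(Nh)=N+F\otimes H$. By approximation we may assume that $h$ is finite. Let $v\in\dcl(Nh)$. In Proposition \ref{Pi}(c), the vector $\Pi^{h_2/N_1}v$ is a sum of elements of $F$ evaluated at the coordinates of $h_2$. Its image under $\E_{Nh}$ lies in $F\otimes H$. So the right derivative of $P_\rho v$ lies in $F\otimes H$, and $v-\E_Nv\in F\otimes H$.
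\end{proof}

\begin{proposition}\label{structure}
Suppose that $T$ is stable, $\M$ is superreflexive, and every small set lies in a model which is linear for $(p,F)$. Then assertion (b) of Theorem \ref{main} and the statements following it hold, with this $F$ and with $E=\acl(\emptyset)$.
\end{proposition}

\begin{proof}
1) \emph{Removing the parameters.} A Gaussian type of a finite tuple is based on some linear model. By (L1) it is the type of a tuple in $F\otimes H$. So there are only boundedly many such global types, and none of them forks over $\emptyset$. In particular $p$ and the functions in $F$ are defined over the imaginary algebraic closure of $\emptyset$. We take Morley families over that set.

The space $E$ is separable, and $\E_\emptyset$ vanishes on $F\otimes H$. So the spaces $Y_H=E\oplus(F\otimes H)$ form an invariant sum.

2) \emph{If $h$ is a Morley family spanning $H$, then $\acl(h)=Y_H$.} Let $y\in\acl(h)$; we may assume that $h$ is countable. Choose a linear model $N$ independent from $(y,h)$, so that $\E_Ny=\E_\emptyset y\in E$. For a finite part $h'$ of $h$, the tuple $(h',y-\E_Ny)$ is Gaussian by (L1). By Corollary \ref{regress}(a) and Proposition \ref{Pi}(b), $\E_{Nh'}(y-\E_Ny)\in F\otimes H$. Let $h'$ increase to $h$.

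3) \emph{Every small algebraically closed set $Z$ is some $Y_H$.} Take a maximal Morley family $h$ in $Z$, and let $y\in Z$. Choose a linear model $N\supset h$ independent from $y$ over $h$. Then $\E_Ny=\E_hy\in Z$, so $w=y-\E_hy\in Z$. If $w\neq0$, take $e$ as in (L1) and (L2). By (1), $(w,e)$ is independent from $N$, so $e\in\acl(w)\subset Z$. This contradicts maximality. Thus $Z=\acl(h)=Y_H$.

4) \emph{Every infinite dimensional $Y_H$ is an elementary submodel.} By (3), a model of uncountable density $\kappa$ is some $Y_H$ with $\dim H=\kappa$. Morley families of the same size are conjugate, so every nonseparable $Y_H$ is an elementary submodel.

Let $Z=Y_H$ be separable and infinite dimensional, and let $y=[y_n]_\U\in\M_\U$ be algebraic over $Z_\U$. Morley sequences of the $y_n$ over $Z$ give a sequence indiscernible over $Z_\U$ which starts with $y$. This sequence must be constant. By \eqref{rate}, $y=[\E_Zy_n]_\U\in Z_\U$. So $Z_\U$ is algebraically closed and nonseparable. By the previous paragraph and (3) it is elementary in $\M_\U$, and hence $Z$ is elementary in $\M$.

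Finally, a surjective linear isometry between two models preserves $\acl(\emptyset)=E$. It therefore preserves the dimension of the quotient $F\otimes H$, and so that of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor:main}]
Assume (a). Then $T$ is stable by Fact \ref{fact:cat}, and $\M$ is superreflexive by Theorem \ref{super}. Lemma \ref{islinear} and Proposition \ref{structure} give the theorem.

Extend a maximal Morley family in $X$ to one in an ultrapower of $X$. This shows that the quotient is isomorphic to $F\otimes H'$ for some Hilbert space $H'$. The separable members of the class have $\dim H=\aleph_0$ if $E$ is finite dimensional, and $\dim H\in\{0,1,2,\dots,\aleph_0\}$ otherwise.
\end{proof}

\section{Addendum: modular and Nakano direct sums}\label{sec:addendum}

\begin{proof}[Proof of Theorem \ref{criterion}]
We check the hypotheses of Proposition \ref{structure}. They concern types over small models, so we may work in a sufficiently saturated ultrapower $G\oplus K$. The unitary operators of $K$ act on it as automorphisms. By the Löwenheim--Skolem theorem, each set of size $\lambda\ge|G|+\aleph_0$ lies in an elementary submodel $N=G\oplus K_0$ of density at most $\lambda$.

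The type over $N$ of $v+k$, with $v\in N$ and $k\perp K_0$, is determined by $v$ and $\|k\|$. So the types over $N$ have density at most $\lambda$, and the theory is stable.

If such a type is invariant under change of sign, then $v+k\equiv_Nv-k\equiv_N-v+k$. It is then invariant under translation by $2v$, so $v=0$. Let $p$ be the type of the unit vectors of $K_0^\perp$. Its nonforking extension to a larger model $G\oplus K_1$ is invariant under change of sign, so it is the type of the unit vectors of $K_1^\perp$. Hence the Morley sequences in $p$ are the orthonormal sequences in $K_0^\perp$, and $p$ is Gaussian.

A Morley sequence in any $1$-type over $N$ has the form $(v+k_i)$, with the $k_i$ orthogonal and of equal norm. It satisfies \eqref{cesaro}. As at the start of the proof of Theorem \ref{super}, this gives superreflexivity.

For $e\models p$ we have $\dcl(Ne)=N+\K e$, so $F=\K$. Conditions (L1) and (L2) are now immediate. Vectors outside $G$ have noncompact orbits, so $E=\acl(\emptyset)\subset G$. The spaces $Y_H$ are therefore the spaces $E\oplus K$, and Proposition \ref{structure} completes the proof.
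\end{proof}

Taking $X=G$ shows that hypothesis (i) of \cite[Theorem 2.1]{HR} alone implies uncountable categoricity. By \cite[Proposition 3.1]{HR}, that hypothesis holds for the spaces in the next statement.

\begin{corollary}
Let $(E_n)$ be nonzero finite dimensional normed spaces whose Jordan--von Neumann constants tend to $1$. Then their Nakano direct sum is uncountably categorical for every sequence of exponents $p_n\ge1$ tending to $2$. In particular $(\bigoplus E_n)_{\ell_2}$ is uncountably categorical.
\end{corollary}

In \cite{HR} this is obtained when all $p_n$ differ from $2$, and under further geometric conditions on the summands with exponent $2$.

\begin{thebibliography}{BBHU}

\bibitem[AS]{AS} N. Alon and M. Szegedy, \emph{Large sets of nearly orthogonal vectors}, Graphs Combin. 15 (1999), 1--4.

\bibitem[BY]{BY} I. Ben Yaacov, \emph{Uncountable dense categoricity in cats}, J. Symbolic Logic 70 (2005), 829--860.

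\bibitem[BBHU]{BBHU} I. Ben Yaacov, A. Berenstein, C. W. Henson and A. Usvyatsov, \emph{Model theory for metric structures}, London Math. Soc. Lecture Note Ser. 350 (2008), 315--427.

\bibitem[BU]{BU} I. Ben Yaacov and A. Usvyatsov, \emph{Continuous first order logic and local stability}, Trans. Amer. Math. Soc. 362 (2010), 5213--5259.

\bibitem[FHS]{FHS} I. Farah, B. Hart and D. Sherman, \emph{Model theory of operator algebras I: stability}, Bull. London Math. Soc. 45 (2013), 825--838.

\bibitem[Fe]{Fe} U. Feige, \emph{Randomized graph products, chromatic numbers, and the Lov\'asz $\vartheta$-function}, Combinatorica 17 (1997), 79--90.

\bibitem[FR]{FR} P. Frankl and V. R\"odl, \emph{Forbidden intersections}, Trans. Amer. Math. Soc. 300 (1987), 259--286.

\bibitem[HS]{HS} U. Haagerup and E. St{\o}rmer, \emph{Equivalence of normal states on von Neumann algebras and the flow of weights}, Adv. Math. 83 (1990), 180--262.

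\bibitem[Ha1]{Ha1} J. Hanson, \emph{Indiscernible subspaces and minimal wide types}, arXiv:2004.03062.

\bibitem[Ha2]{Ha2} J. Hanson, \emph{Strongly minimal sets and categoricity in continuous logic}, arXiv:2011.00610.

\bibitem[HR]{HR} C. W. Henson and Y. Raynaud, \emph{Asymptotically hilbertian modular Banach spaces: examples of uncountable categoricity}, arXiv:1606.03122.

\bibitem[HU]{HU} C. Houdayer and Y. Ueda, \emph{Asymptotic structure of free product von Neumann algebras}, arXiv:1503.02460.

\bibitem[IR]{IR} J. M. Isidro and A. Rodr\'{\i}guez-Palacios, \emph{On the definition of real $W^*$-algebras}, Proc. Amer. Math. Soc. 124 (1996), 3407--3410.

\bibitem[KP]{KP} K. Khanaki and P. Poitevin, \emph{Separable models of an NIP Banach space theory}, arXiv:2611.33260.

\bibitem[KM]{KM} J.-L. Krivine and B. Maurey, \emph{Espaces de Banach stables}, Israel J. Math. 39 (1981), 273--295.

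\bibitem[Ng]{Ng} K.-F. Ng, \emph{On a theorem of Dixmier}, Math. Scand. 29 (1971), 279--280.

\bibitem[NS]{NS} N. Nisan and M. Szegedy, \emph{On the degree of Boolean functions as real polynomials}, Comput. Complexity 4 (1994), 301--313.

\bibitem[Pa]{Pa} T. W. Palmer, \emph{Real $C^*$-algebras}, Pacific J. Math. 35 (1970), 195--204.

\bibitem[P]{P} G. Pisier, \emph{Holomorphic semi-groups and the geometry of Banach spaces}, Ann. of Math. 115 (1982), 375--392.

\bibitem[SU1]{SU1} S. Shelah and A. Usvyatsov, \emph{Model theoretic stability and categoricity for complete metric spaces}, Israel J. Math. 182 (2011), 157--198.

\bibitem[SU2]{SU2} S. Shelah and A. Usvyatsov, \emph{Minimal stable types in Banach spaces}, Adv. Math. 355 (2019), 106738; arXiv:1402.6513.

\end{thebibliography}
\end{document}
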